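\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{nonumtheorem}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\lambda}
\newcommand{\Ent}{\mathbf{H}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Sums of linear transformations]{Bukh's conjecture on sums of linear transformations in $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture of Bukh, in the form given to it by Conlon and Lim, predicts that
\[ |L_1A+\cdots+L_kA|\geq\big(|\det L_1|^{1/d}+\cdots+|\det L_k|^{1/d}\big)^d|A|-o(|A|) \]
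for finite sets $A\subset\Z^d$, whenever the integer matrices $L_1,\dots,L_k$ are irreducible and coprime. We prove this for all $k$ and $d$. We also give a variational formula for the optimal constant when one of the matrices is nonsingular. The proof compares finite subsets of $\Z^d$ with compact subsets of a product of real and $p$-adic spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $L=(L_1,\dots,L_k)$ be a tuple of $d\times d$ integer matrices. For a finite set $A\subset\Z^d$, write
\[ L(A)=L_1A+\cdots+L_kA=\{L_1a_1+\cdots+L_ka_k:a_1,\dots,a_k\in A\}. \]
We are interested in how small $L(A)$ can be when $L$ is fixed and $|A|$ is large. For $d=1$ this is the problem of sums of dilates, and the answer was found by Bukh \cite{bukh}.

\begin{theorem}[Bukh]
If $L_1,\dots,L_k$ are integers with no common factor, then $|L(A)|\geq(|L_1|+\cdots+|L_k|)|A|-o(|A|)$ for finite sets $A\subset\Z$.
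\end{theorem}

Intervals show that the constant is best possible. The error term was later reduced to $O(1)$ by Balog and Shakan \cite{balog-shakan} for $k=2$, and by Shakan \cite{shakan} in general.

In higher dimensions, a guess is supplied by the Brunn--Minkowski inequality \cite{gardner}. This says that nonempty compact sets $C_1,\dots,C_k\subset\R^d$ satisfy
\begin{equation}\label{eq:bm}
\vol(C_1+\cdots+C_k)^{1/d}\geq\vol(C_1)^{1/d}+\cdots+\vol(C_k)^{1/d},
\end{equation}
where $\vol$ is Lebesgue measure. In particular $\vol(L(\Omega))\geq\beta(L)\vol(\Omega)$ for compact $\Omega\subset\R^d$, where
\[ \beta(L)=\big(|\det L_1|^{1/d}+\cdots+|\det L_k|^{1/d}\big)^d. \]
Finite sets can violate this bound for two reasons. The set $A$ may lie in a subspace preserved by every $L_i$, so that the true dimension is less than $d$. Also, multiplying all the matrices by a common factor increases $\beta(L)$ without changing $|L(A)|$. Bukh conjectured that there are no other obstructions. The appropriate hypotheses were worked out by Conlon and Lim \cite{conlon-lim}, who corrected the original formulation.

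\begin{definition}[Irreducible and coprime tuples]
The tuple $L$ is irreducible if there are no subspaces $U,V\subset\Q^d$ with $0<\dim U=\dim V<d$ and $L_iU\subset V$ for all $i$. It is coprime if $|\det P\det Q|\geq1$ whenever $P,Q\in\mathrm{GL}_d(\Q)$ and all the matrices $PL_iQ$ have integer entries.
\end{definition}

\begin{conjecture}[Bukh; Conlon--Lim]\label{conj}
If $L$ is irreducible and coprime, then $|L(A)|\geq\beta(L)|A|-o(|A|)$ for finite sets $A\subset\Z^d$.
\end{conjecture}

After early progress by Mudgal \cite{mudgal} and by Krachun and Petrov \cite{kp1}, the case of two summands was settled in \cite{conlon-lim}.

\begin{theorem}[Conlon--Lim]
If $L=(L_1,L_2)$ is irreducible and coprime, then there is $\sigma>0$ such that $|L(A)|\geq\beta(L)|A|-O(|A|^{1-\sigma})$ for finite sets $A\subset\Z^d$.
\end{theorem}

When $L_1$ is nonsingular and the quotients $L_1^{-1}L_i$ commute, the problem becomes one about dilates by algebraic numbers. Krachun and Petrov \cite{kp2} found the optimal constant for $A+\alpha A$ when $\alpha$ is an algebraic integer. Conlon and Lim \cite{conlon-lim2} then found it for every irreducible coprime tuple with commuting quotients. Irreducible tuples of three or more matrices usually do not arise from a number field in this way, and to our knowledge Conjecture \ref{conj} has remained open in general for every $k\geq3$.

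One difficulty in passing from \eqref{eq:bm} to finite sets is already visible for the map $x\mapsto2x$, which doubles length but preserves cardinality. The discrepancy disappears if $\Z$ is placed diagonally in $\R\times\Q_2$, because the map halves measure in the second factor. We shall see that a group of this kind gives an asymptotically exact model for the discrete problem, and that the expected inequality can be proved in the model.

\begin{nonumtheorem}[Theorem \ref{thm:main}, simplified version]
Conjecture \ref{conj} is true. More precisely, if $L$ is irreducible and coprime, then every finite set $A\subset\Z^d$ with $|A|\geq3$ satisfies
\[ |L(A)|\geq\beta(L)|A|-O\left(|A|\frac{\log\log|A|}{\log|A|}\right). \]
\end{nonumtheorem}

The constant $\beta(L)$ is sharp when each $L_i$ is a multiple of an orthogonal matrix, as the lattice points in a large ball show. Our error term is weaker than those quoted above for $d=1$ and for $k=2$, and we do not expect it to be optimal.

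Section 2 contains the full statement, which identifies the optimal constant also when it exceeds $\beta(L)$. There we also outline the proof and work out two families of examples.

\section{Statement of results}

Conjecture \ref{conj} is trivial if every $L_i$ is singular. After reordering, we therefore assume from now on that
\[ D=|\det L_1|\neq0. \]
Put
\[ \Q_D=\prod_{p\mid D}\Q_p,\qquad\Z_D=\prod_{p\mid D}\Z_p,\qquad G=\R^d\times\Q_D^d, \]
where $\Z_p$ is the ring of $p$-adic integers. If $D=1$ then $G=\R^d$. We regard $\Q^d$ as a subgroup of $G$ through the diagonal embedding, and let rational matrices act on each factor. The letter $\vol$ denotes Haar measure on whichever group is under discussion, normalized so that $[0,1]^d$ and $\Z_p^d$ have measure one.

The matrix $L_1$ multiplies measure by $D$ on $\R^d$, and by $\prod_{p\mid D}|D|_p=1/D$ on $\Q_D^d$. Hence it preserves measure on $G$.

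Let $Z$ be a finite product of real and $p$-adic vector spaces of finite dimension, and let $S=(S_1,\dots,S_k)$ be a tuple of continuous endomorphisms of $Z$. Define
\[ \gamma(S;Z)=\inf_\Omega\frac{\vol(S(\Omega))}{\vol(\Omega)},\qquad S(\Omega)=S_1\Omega+\cdots+S_k\Omega, \]
where $\Omega$ ranges over compact subsets of $Z$ of positive measure. We abbreviate $\gamma(L;G)$ to $\gamma$.

\begin{theorem}\label{thm:main}
Let $L$ be an irreducible tuple of $d\times d$ integer matrices with $\det L_1\neq0$.
\begin{enumerate}
\item Every finite set $A\subset\Z^d$ with $|A|\geq3$ satisfies
\[ |L(A)|\geq\gamma|A|-O\left(|A|\frac{\log\log|A|}{\log|A|}\right). \]
\item The minimum of $|L(A)|$ over sets $A\subset\Z^d$ of size $n$ is $(\gamma+o(1))n$.
\item If $L$ is also coprime, then $\gamma\geq\beta(L)$.
\end{enumerate}
\end{theorem}

Throughout, constants implied by $O$, $\ll$ and $\gg$ may depend on $L$, but never on $A$.

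\subsection{Outline of proof of Theorem \ref{thm:main}}

Our plan resembles the one that Shao \cite{shao} used to find the largest additive energy of a set with no large piece of low rank. First, a sharp inequality for compact sets is proved by rearranging fibers. Next, it is transferred to finite sets by thickening each point to a box, at the cost of a boundary term. Finally, Freiman's theorem is used to control that term. For ordinary sumsets, this combination of compressions and Freiman's theorem appears in the work of Green and Tao \cite{green-tao}; see also \cite{bollobas-leader}.

It is convenient to put $T_i=L_1^{-1}L_i$ and $T=(T_1,\dots,T_k)$. Then $T_1$ is the identity, and
\begin{equation}\label{eq:T}
|T(A)|=|L(A)|,\qquad\gamma(T;G)=\gamma.
\end{equation}
The transfer step uses two boxes, one much smaller than the other.

\begin{proposition}[Sums in $\Z^d$]\label{prop:Zd}
Let $A\subset\Z^d$ be finite and nonempty, and let $B'\subset B$ be compact subsets of $G$ of positive measure. Put
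\[ B^+=B+T_2B'+\cdots+T_kB',\qquad\theta=1-\frac{\vol(A+B')}{\vol(A+B)}. \]
Then
\[ |L(A)|\,\vol(B^+)\geq\gamma\big(|A|\,\vol(B)-\theta\,|A+A|\,\vol(B+B)\big). \]
\end{proposition}

Here $\theta$ plays the role of the boundary term. We need $B'$ to be so small that $B^+$ is hardly larger than $B$, and yet so large that $A+B'$ fills most of $A+B$. If $|L(A)|\leq\gamma|A|$, then $A$ has small doubling, and Freiman's theorem gives a long arithmetic progression covered by a few translates of $A-A$. By irreducibility, the images of this progression under products of the $T_i$ span $\R^d$. From them we build a long nested sequence of boxes, two consecutive members of which serve as $B$ and $B'$.

The proof of Proposition \ref{prop:Zd} applies the definition of $\gamma$ to level sets of the local density of $A$. Local densities at a well-chosen real scale were used for this problem by Krachun and Petrov \cite{kp1,kp2}. The $p$-adic coordinates carry the congruence information that Conlon and Lim \cite{conlon-lim2} record in their lattice densities.

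The inequality for compact sets is as follows.

\begin{proposition}[Sums in $\R^d\times\Q_D^d$]\label{prop:G}
Let $L$ be coprime. Let $\R^d=U_1\oplus\cdots\oplus U_m$, where each $U_j$ is invariant under every $T_i$ and has dimension $d_j\geq1$. Then
\begin{equation}\label{eq:G}
D\prod_{j=1}^m\left(\sum_{i=1}^k\big|\det(T_i|_{U_j})\big|^{1/d_j}\right)^{d_j}\leq\gamma\leq\gamma(L;\R^d).
\end{equation}
If $\gcd(\det L_1,\dots,\det L_k)=1$, then $\gamma=\gamma(L;\R^d)$.
\end{proposition}

For $m=1$ the left side of \eqref{eq:G} equals $\beta(L)$, which gives part (3) of Theorem \ref{thm:main}. We do not know whether $\gamma=\gamma(L;\R^d)$ for every coprime tuple.

Coprimality is a condition on lattices, whereas Proposition \ref{prop:G} concerns arbitrary compact sets. The next result bridges this gap, and it is the reason that no commutativity is needed.

\begin{proposition}[Sums in finite groups]\label{prop:finite}
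Let $S_1,\dots,S_k$ be endomorphisms of a finite abelian group $Z$. If $|S_1W+\cdots+S_kW|\geq|W|$ for every subgroup $W$ of $Z$, then $|S_1E+\cdots+S_kE|\geq|E|$ for every subset $E$ of $Z$.
\end{proposition}

This is obvious if some $S_i$ is invertible. However, the hypothesis can hold even when every linear combination of the $S_i$ is singular. The three cross products $x\mapsto e_i\times x$ on $(\Z/p\Z)^3$ are an example.

\subsection{Connection with sums of algebraic dilates}

Suppose that $L$ is irreducible and coprime, and that the $T_i$ commute. They then generate a number field $F$ of degree $d$. The space $\R^d\cong F\otimes\R$ splits into lines and planes, on which the $T_i$ act as real and complex scalars. A product of intervals and discs shows that the two sides of \eqref{eq:G} agree, so
\[ \gamma=D\prod_{\tau:F\to\mathbb{C}}\big(|\tau(T_1)|+\cdots+|\tau(T_k)|\big), \]
where the product is over all $d$ embeddings. Thus Theorem \ref{thm:main} contains the result of \cite{conlon-lim2} mentioned in the introduction. For instance, if $L_1=I$ and $L_2=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, then $\gamma=5$ while $\beta(L)=4$.

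\subsection{Application to dilates by quaternions}

Identify $\Z^4$ with the ring of quaternions having integer coordinates.

\begin{corollary}[Quaternion dilates]
Let $\alpha_1,\dots,\alpha_k\in\Z^4$ be nonzero quaternions whose norms $|\alpha_i|^2$ have no common factor. Suppose that the quotients $\alpha_1^{-1}\alpha_i$ do not all commute. Then
\[ \min_{A\subset\Z^4,\ |A|=n}|\alpha_1A+\cdots+\alpha_kA|=\big((|\alpha_1|+\cdots+|\alpha_k|)^4+o(1)\big)n. \]
\end{corollary}

\begin{proof}
Let $L_i$ be left multiplication by $\alpha_i$. It is $|\alpha_i|$ times an orthogonal map and has determinant $|\alpha_i|^4$. The quotients generate the whole division algebra of rational quaternions, since its proper subalgebras are commutative. This algebra has no nonzero proper left ideal, so $L$ is irreducible.

If all $PL_iQ$ are integral, then $|\alpha_i|^4\det P\det Q\in\Z$ for all $i$, and hence $\det P\det Q\in\Z$. So $L$ is coprime. A ball shows that $\gamma(L;\R^4)\leq\beta(L)$. Therefore $\gamma=\beta(L)$ by Proposition \ref{prop:G}, and Theorem \ref{thm:main} applies.
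\end{proof}

\section{Sums in $\R^d\times\Q_D^d$}

This section is devoted to Propositions \ref{prop:finite} and \ref{prop:G}.

\subsection{The finite case}

We use a doubling argument for entropy. Such arguments go back to Lieb \cite{lieb} and to Geng and Nair \cite{geng-nair}. They were used in finite groups by Gowers, Green, Manners and Tao \cite{ggmt}, and by Lau and Nair \cite{lau-nair}, who also reduce an entropy inequality to the case of subgroups. In our problem the $k$ summands must have the same distribution, and conditioning destroys this property. We restore it by allowing the distribution itself to be random.

\begin{proof}[Proof of Proposition \ref{prop:finite}]
Let $\Delta$ be the simplex of probability distributions on $Z$, and let $\Ent$ denote Shannon entropy. For $\mu_1,\dots,\mu_k\in\Delta$, put
\[ \Phi(\mu_1,\dots,\mu_k)=\Ent(S_1X_1+\cdots+S_kX_k), \]
where the $X_i$ are independent with distributions $\mu_i$. For a Borel probability measure $\pi$ on $\Delta$, define
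\[ e(\pi)=\int\Ent(\mu)\,d\pi(\mu),\qquad\delta(\pi)=\int\Phi\,d\pi^{\otimes k}-e(\pi). \]
It is enough to prove that $\delta(\pi)\geq0$ for all $\pi$. Indeed, if $\pi$ is the point mass at the uniform distribution on a nonempty set $E$, then $\delta(\pi)\leq\log|S(E)|-\log|E|$.

The measures $\pi$ form a compact space in the weak topology, on which $e$ and $\delta$ are continuous. We may therefore choose $\pi$ to minimize $\delta$ and, subject to this, to maximize $e$.

Draw $\mu,\mu'$ independently from $\pi$. Then draw $X,X'$ independently from $\mu,\mu'$. Let $\pi^+$ be the law of $\mu*\mu'\in\Delta$. Let $\pi^-$ be the law of the conditional distribution of $X$ given $\mu$, $\mu'$ and $X+X'$, which is again a random element of $\Delta$. For fixed $\mu,\mu'$, the chain rule gives
\[ \Ent(X)+\Ent(X')=\Ent(X+X')+\Ent(X\mid X+X'), \]
and averaging yields
\begin{equation}\label{eq:chain}
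2e(\pi)=e(\pi^+)+e(\pi^-).
\end{equation}

Now take $k$ independent copies $(\mu_i,\mu_i',X_i,X_i')$ of this experiment, and put $Y=\sum_iS_iX_i$ and $Y'=\sum_iS_iX_i'$. The sum $Y+Y'$ is a function of the $k$ sums $X_i+X_i'$. Hence, for fixed values of all the $\mu_i$ and $\mu_i'$,
\begin{align*}
\Ent(Y)+\Ent(Y')&=\Ent(Y+Y')+\Ent(Y\mid Y+Y')\\
&\geq\Ent\Big(\sum_iS_i(X_i+X_i')\Big)+\Ent(Y\mid X_1+X_1',\dots,X_k+X_k').
\end{align*}
The variables $X_1,\dots,X_k$ remain independent under the last conditioning. In the full experiment, their conditional distributions are $k$ independent samples from $\pi^-$. Averaging and subtracting \eqref{eq:chain}, we obtain
\[ 2\delta(\pi)\geq\delta(\pi^+)+\delta(\pi^-). \]
Thus $\pi^+$ also minimizes $\delta$, and so $e(\pi^+)\leq e(\pi)$.

On the other hand, for any fixed $\mu,\mu'$ we have
\[ \Ent(\mu*\mu')=\Ent(X+X')\geq\Ent(X+X'\mid X')=\Ent(\mu). \]
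Equality must therefore hold for $\pi^{\otimes2}$-almost every pair. By continuity it holds for all $\mu,\mu'\in\supp\pi$. Equality means that $X+X'$ is independent of $X'$, so $\mu$ is invariant under translation by every element of $\supp\mu'-\supp\mu'$.

Let $W$ be the subgroup generated by the sets $\supp\mu'-\supp\mu'$ with $\mu'\in\supp\pi$. Every $\mu\in\supp\pi$ is $W$-invariant and is supported on a single coset of $W$, so it is uniform on that coset. For $\mu_1,\dots,\mu_k\in\supp\pi$, the sum $\sum_iS_iX_i$ is then uniform on a coset of $S(W)$. We conclude that
\[ \delta(\pi)=\log|S(W)|-\log|W|\geq0. \qedhere \]
\end{proof}

\begin{lemma}\label{lem:padic}
If $L$ is coprime, then $\gamma(L;\Q_D^d)\geq1$, and hence $\gamma(T;\Q_D^d)\geq D$.
\end{lemma}

\begin{proof}
Let $q$ be a positive integer and let $W=\Lambda/q\Z^d$ be a subgroup of $(\Z/q\Z)^d$. Then $L(W)=\Lambda'/q\Z^d$, where $\Lambda'=L(\Lambda)+q\Z^d$. Write $\Lambda=Q\Z^d$ and $\Lambda'=P^{-1}\Z^d$ with $P,Q\in\mathrm{GL}_d(\Q)$. Each $PL_iQ$ maps $\Z^d$ into itself, so coprimality gives
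\[ |L(W)|/|W|=|\det P\det Q|\geq1. \]
By Proposition \ref{prop:finite}, $|L(E)|\geq|E|$ for all $E\subset(\Z/q\Z)^d$.

The measure of a compact subset of $\Z_D^d$ is the limit, as $n\to\infty$, of the density of its image in $(\Z/D^n\Z)^d$. It follows that $\vol(L(E))\geq\vol(E)$ for compact $E\subset\Z_D^d$. Any compact subset of $\Q_D^d$ can be moved into $\Z_D^d$ by multiplying it by a power of $D$, and this scales both sides equally. The last assertion holds because $L_1^{-1}$ multiplies measure on $\Q_D^d$ by $D$.
\end{proof}

\subsection{The general case}

The factors of $G$ are combined by compressing each fiber to an interval of the same measure.

\begin{lemma}[Compression]\label{lem:compress}
Let $S_1,\dots,S_k$ act coordinatewise on a product $Z_1\times Z_2$. Suppose that $b>0$ and that
\[ \vol(S_1C_1+\cdots+S_kC_k)\geq b\min_i\vol(C_i) \]
for all nonempty compact sets $C_1,\dots,C_k\subset Z_2$. Then
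\[ \gamma(S;Z_1\times Z_2)\geq b\,\gamma(S;Z_1). \]
\end{lemma}

\begin{proof}
Let $\Omega\subset Z_1\times Z_2$ be compact, and let $\Omega_x\subset Z_2$ be its fiber over $x\in Z_1$. Replacing $\Omega_x$ by the interval $(0,\vol(\Omega_x)]$ produces a subset of $Z_1\times(0,\infty)$ of measure $\vol(\Omega)$. Its slice at height $t>0$ is
\[ \Omega[t]=\{x\in Z_1:\vol(\Omega_x)\geq t\}. \]
Since $\Omega$ is compact, an open set containing $\Omega_x$ contains all nearby fibers. Thus $\vol(\Omega_x)$ is upper semicontinuous in $x$, and $\Omega[t]$ is compact.

Put $\Sigma=S(\Omega)$. If $x_1,\dots,x_k\in\Omega[t]$, then the fiber of $\Sigma$ over $\sum_iS_ix_i$ contains $\sum_iS_i\Omega_{x_i}$, which has measure at least $bt$. In other words $S(\Omega[t])\subset\Sigma[bt]$. Therefore
\[ \vol(\Sigma)=b\int_0^\infty\vol(\Sigma[bt])\,dt\geq b\,\gamma(S;Z_1)\int_0^\infty\vol(\Omega[t])\,dt=b\,\gamma(S;Z_1)\vol(\Omega). \qedhere \]
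\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:G}]
By \eqref{eq:bm}, the tuple $T$ satisfies the hypothesis of Lemma \ref{lem:compress} on $U_j$ with the constant
\[ b_j=\Big(\sum_{i=1}^k\big|\det(T_i|_{U_j})\big|^{1/d_j}\Big)^{d_j}. \]
Removing the factors $U_1,\dots,U_m$ from $G$ one at a time, and then using Lemma \ref{lem:padic}, we get
\[ \gamma=\gamma(T;G)\geq b_1\cdots b_m\,\gamma(T;\Q_D^d)\geq D\,b_1\cdots b_m. \]
The upper bound in \eqref{eq:G} follows from the inclusion $L(\Omega\times\Z_D^d)\subset L(\Omega)\times\Z_D^d$ for compact $\Omega\subset\R^d$.

Finally, suppose that the determinants have no common factor. For each $p\mid D$, some $L_i$ has determinant prime to $p$ and so preserves measure on $\Q_p^d$. A sum $L_1C_1+\cdots+L_kC_k$ of nonempty sets contains a translate of $L_iC_i$. Hence $L$ satisfies the hypothesis of Lemma \ref{lem:compress} on $\Q_p^d$ with $b=1$. Removing these factors one at a time gives $\gamma\geq\gamma(L;\R^d)$.
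\end{proof}

\section{Sums in $\Z^d$}

We now prove Proposition \ref{prop:Zd} and show how to choose the boxes in it. We begin with two estimates that mix counting measure with Haar measure. The first is a form of Ruzsa's triangle inequality.

\begin{lemma}\label{lem:mixed}
Let $A,X\subset G$ be finite nonempty sets, let $B\subset G$ be compact, and put $f=\sum_{a\in A}1_{a+B}$. Then
\begin{align}
|A|\,\vol(X+B)&\leq|A-X|\,\vol(A+B),\label{eq:triangle}\\
(\max f)\,\vol(A+B)&\leq|A+A|\,\vol(B+B).\label{eq:max}
\end{align}
\end{lemma}

\begin{proof}
Let $z=x+b$ with $x\in X$ and $b\in B$. Then $z+(a-x)\in A+B$ for each $a\in A$, so
\[ \sum_{y\in A-X}1_{A+B}(z+y)\geq|A|. \]
Integrating over $z\in X+B$ gives \eqref{eq:triangle}.

For \eqref{eq:max}, fix a point $x$ at which $f$ is largest. If $y\in a'+B$ with $a'\in A$, then $x+y\in a+a'+B+B$ for each of the $f(x)$ elements $a\in A$ with $x\in a+B$. Hence
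\[ \sum_{s\in A+A}1_{s+B+B}(x+y)\geq f(x), \]
and we integrate over $y\in A+B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Zd}]
Thicken $A$ and $T(A)$ by setting
\[ f=\sum_{a\in A}1_{a+B},\qquad g=\sum_{s\in T(A)}1_{s+B^+}. \]
For a positive integer $t$, let
\[ \Omega_t=\{x\in A+B':f(x)\geq t\}. \]
This is a finite union of intersections of compact sets, so it is compact.

We claim that $g\geq t$ on $T(\Omega_t)$. Let $z=x_1+T_2x_2+\cdots+T_kx_k$ with all $x_i\in\Omega_t$. For $i\geq2$, choose $a_i\in A$ with $x_i\in a_i+B'$. There are at least $t$ elements $a\in A$ with $x_1\in a+B$. They give distinct elements
\[ s=a+T_2a_2+\cdots+T_ka_k\in T(A), \]
each of which satisfies $z-s\in B^+$. This proves the claim.

Summing over $t$ and using \eqref{eq:T}, we obtain
\[ |L(A)|\,\vol(B^+)=\int_Gg\geq\sum_{t\geq1}\vol(T(\Omega_t))\geq\gamma\sum_{t\geq1}\vol(\Omega_t)=\gamma\int_{A+B'}f. \]
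The function $f$ is supported on $A+B$ and has integral $|A|\vol(B)$. The part of $A+B$ outside $A+B'$ has measure $\theta\vol(A+B)$. Hence
\[ \int_{A+B'}f\geq|A|\,\vol(B)-\theta\,(\max f)\,\vol(A+B), \]
and \eqref{eq:max} finishes the proof.
\end{proof}

For the rest of the paper, $L$ is irreducible. The matrices $M_i=DT_i$ have integer entries. Let $R$ be the ring generated by $I,M_2,\dots,M_k$, and fix a basis $w_1,\dots,w_r$ of $R$ as an abelian group. No subspace $U$ of $\Q^d$ with $0<\dim U<d$ is invariant under $R$, since $U$ and $V=L_1U$ would contradict irreducibility.

For $v\in\Z^d$ and a positive integer $N$, consider the progression
\[ P(v,N)=\{n_1w_1v+\cdots+n_rw_rv:n_l\in\Z,\ |n_l|\leq N\}. \]
It need not be proper.

\begin{lemma}[Choice of boxes]\label{lem:boxes}
Let $A\subset\Z^d$ be finite and nonempty, let $v\in\Z^d$ be nonzero, and let $N$ be sufficiently large in terms of $L$. Suppose that $|A-A-P(v,N)|\leq K|A|$. Then there are sets $B'\subset B$ as in Proposition \ref{prop:Zd} with
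\[ \vol(B+B)=2^d\vol(B),\qquad\frac{\vol(B^+)}{\vol(B)}\leq1+O\left(\frac1{\log N}\right),\qquad\theta\ll\log K\cdot\frac{\log\log N}{\log N}. \]
The implied constants do not depend on $v$.
\end{lemma}

\begin{proof}
Define
\[ C=\Big\{\sum_{l=1}^rt_lw_lv:t_l\in[-1,1]\Big\}\subset\R^d,\qquad\Gamma=\Big\{\sum_{l=1}^rs_lw_lv:s_l\in\Z_D\Big\}\subset\Q_D^d. \]
The vectors $w_lv$ span a nonzero $R$-invariant subspace, so they span $\Q^d$. Thus $C$ is a symmetric convex body and $\Gamma$ is a compact open subgroup. Each $M_iw_l$ is an integer combination of $w_1,\dots,w_r$, with coefficients depending only on $L$. Hence there is $\kappa=O(1)$ such that
\begin{equation}\label{eq:inv}
T_iC\subset\kappa C,\qquad T_i\Gamma\subset D^{-1}\Gamma\qquad(2\leq i\leq k).
\end{equation}

Put $M=\log N$ and $J=\lfloor\log N/\log(DM)\rfloor$, so that $J\gg\log N/\log\log N$. For $0\leq j\leq J$ let
\[ B_j=(NM^{-j}C)\times(D^j\Gamma). \]
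These sets decrease as $j$ increases. We claim that
\begin{equation}\label{eq:fill}
B_0\subset P(v,N)+B_J.
\end{equation}
A point of $B_0$ has the form $(\sum_lt_lw_lv,\sum_ls_lw_lv)$ with $|t_l|\leq N$ and $s_l\in\Z_D$. Since $D^J\leq N$, each $t_l$ lies in a closed subinterval of $[-N,N]$ of length $D^J$. This interval contains an integer $n_l$ with $s_l-n_l\in D^J\Z_D$. As $|t_l-n_l|\leq D^J\leq NM^{-J}$, our point lies in $\sum_ln_lw_lv+B_J$. This proves \eqref{eq:fill}.

By \eqref{eq:fill}, and by \eqref{eq:triangle} with $X=A+P(v,N)$,
\[ \vol(A+B_0)\leq\vol(A+P(v,N)+B_J)\leq K\vol(A+B_J). \]
Consequently there is some $0\leq j<J$ with
\[ \frac{\vol(A+B_{j+1})}{\vol(A+B_j)}\geq K^{-1/J}\geq1-\frac{\log K}{J}. \]
Take $B=B_j$ and $B'=B_{j+1}$. The bound for $\theta$ follows at once. Since $B$ is the product of a convex body and a group, $\vol(B+B)=2^d\vol(B)$. Finally, \eqref{eq:inv} gives
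\[ B^+\subset\big((1+k\kappa/M)NM^{-j}C\big)\times(D^j\Gamma), \]
so that $\vol(B^+)\leq(1+k\kappa/M)^d\vol(B)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Part (3) was deduced from Proposition \ref{prop:G} in Section 2. It remains to prove parts (1) and (2).

\subsection{The structure of sets with $L(A)$ small}

We need three standard results about finite nonempty sets $X,Y\subset\Z^d$; all can be found in \cite{tao-vu}. Write $Y_n=Y+\cdots+Y-Y-\cdots-Y$, with $n$ summands of each sign.
\begin{itemize}
\item (Pl\"unnecke--Ruzsa inequality.) If $|X+Y|\leq K|X|$, then $|Y_n|\leq K^{2n}|X|$.
\item (Ruzsa's covering lemma.) If $|X+Y|\leq K|X|$, then $Y\subset F+X-X$ for some set $F$ with $|F|\leq K$.
\item (Freiman's theorem.) If $|X+X|\leq K|X|$, then $X$ lies in a progression
\[ Q=\{x_0+n_1x_1+\cdots+n_sx_s:n_i\in\Z,\ 0\leq n_i<N_i\} \]
with $s=O_K(1)$ and $|Q|=N_1\cdots N_s=O_K(|X|)$.
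\end{itemize}

Estimates like the next one appear in \cite{bukh,conlon-lim}. Some care is needed here because $L_2,\dots,L_k$ may all be singular.

\begin{lemma}\label{lem:ring}
Suppose that $L_i\neq0$ for some $i\geq2$. Fix $u_1,\dots,u_s\in R$. If $A\subset\Z^d$ is finite and nonempty with $|L(A)|\leq\gamma|A|$, then
\[ |u_1A+\cdots+u_sA|\ll_{u_1,\dots,u_s}|A|. \]
\end{lemma}

\begin{proof}
Let $R_+$ be the additive group generated by the nonempty products of $M_2,\dots,M_k$. It is a nonzero two-sided ideal of $R$. The finite-dimensional algebra $\Q R$ acts faithfully and irreducibly on $\Q^d$, so it is simple by Wedderburn's theorem. Thus $\Q R_+=\Q R$. In particular $mI\in R_+$ for some positive integer $m$, and so $mR\subset R_+$. Multiplying every $u_l$ by $m$ does not change the size of the sumset. We may therefore assume that $u_1,\dots,u_s\in R_+$.

Translate $A$ so that $0\in A$, and put
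\[ X=\{Da:a\in A\},\qquad Y=M_2A+\cdots+M_kA. \]
Then $|X+Y|=|L(A)|\leq\gamma|X|$. Call a set \emph{controlled} if it is covered by $O(1)$ translates of $Y_n$ for some $n=O(1)$. Controlled sets have size $O(|A|)$, by the Pl\"unnecke--Ruzsa inequality. The sum and the difference of two controlled sets are controlled.

Let $2\leq i\leq k$. The set $M_iA$ is contained in $Y$, so it is controlled. By the covering lemma, $Y\subset F+X-X$ with $|F|\leq\gamma$. Every element of $M_iX$ is a sum of $D$ elements of $Y$, and hence
\[ M_iY\subset M_iF+Y_D. \]
It follows that $M_i$ maps controlled sets to controlled sets. By induction, $uA$ is controlled for each fixed nonempty product $u$ of $M_2,\dots,M_k$. Since $(u\pm u')A\subset uA\pm u'A$, the same is true for each fixed $u\in R_+$. Thus $u_1A+\cdots+u_sA$ is controlled.
\end{proof}

\begin{lemma}\label{lem:ap}
Suppose that $L_i\neq0$ for some $i\geq2$. There is $c=c(L)>0$ with the following property. If $|L(A)|\leq\gamma|A|$ and $|A|\geq2$, then there are a nonzero $v\in\Z^d$ and an integer $N\geq|A|^c/2$ such that
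\[ |A-A-P(v,N)|\ll|A|. \]
\end{lemma}

\begin{proof}
Lemma \ref{lem:ring} gives $|A+A|\ll|A|$. Let $Q\supset A$ be the progression supplied by Freiman's theorem, with rank $s=O(1)$ and with $N_1$ its largest side length. Then $N_1\geq2$ and $N_1\geq|A|^{1/s}$. Put $v=x_1$ and $N=N_1-1$. Since $|Q|=N_1\cdots N_s$, the vector $v$ is nonzero.

The set $P_0=\{nv:n\in\Z,\ |n|\leq N\}$ lies in $Q-Q$, so
\[ |A+P_0|\leq|Q+Q-Q|\leq3^s|Q|\ll|A|. \]
By the covering lemma, $P_0$ is covered by $O(1)$ translates of $A-A$. Now $P(v,N)=w_1P_0+\cdots+w_rP_0$. Therefore $A-A-P(v,N)$ is covered by $O(1)$ translates of
\[ A-A+w_1A-w_1A+\cdots+w_rA-w_rA, \]
which has size $O(|A|)$ by Lemma \ref{lem:ring}.
\end{proof}

\subsection{Proof of the lower bound}

If $L_i=0$ for all $i\geq2$, then $|L(A)|=|A|$ and $\gamma=1$, and part (1) is clear. Otherwise, we may assume that $|A|$ is large and that $|L(A)|\leq\gamma|A|$.

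Take $v$ and $N$ from Lemma \ref{lem:ap}, and then take $B$ and $B'$ from Lemma \ref{lem:boxes}, with $K=O(1)$. We have $|A+A|\ll|A|$ by Lemma \ref{lem:ring}. After division by $\vol(B)$, Proposition \ref{prop:Zd} gives
\[ |L(A)|\left(1+O\left(\frac1{\log N}\right)\right)\geq\gamma|A|\left(1-O\left(\frac{\log\log N}{\log N}\right)\right). \]
Since $N\geq|A|^c/2$, this proves part (1). Together with part (3), it also proves Conjecture \ref{conj}.

\subsection{Proof that the constant is optimal}

Let $0<\epsilon<1$, and choose a compact set $\Omega_0\subset G$ of positive measure with $\vol(L(\Omega_0))<(\gamma+\epsilon)\vol(\Omega_0)$. We first replace it by a finite union of boxes. The sets
\[ V_j=[-2^{-j},2^{-j}]^d\times D^j\Z_D^d \]
form a basis of neighborhoods of $0$ in $G$. By compactness, $\Omega_0\subset F_j+V_j$ for some finite set $F_j\subset\Omega_0$. The set $L(F_j+V_j)$ is contained in $L(\Omega_0)+L(V_j)$, and these compact sets decrease to $L(\Omega_0)$. Hence, for a fixed large $j$, the set $\Omega=F_j+V_j$ satisfies
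\[ \vol(L(\Omega))<(\gamma+\epsilon)\vol(\Omega). \]

The compact group $L(D^j\Z_D^d)$ contains $L_1D^j\Z_D^d$, and hence contains $D^{j+1}\Z_D^d$. So both $\Omega$ and $L(\Omega)$ are finite unions of products of a convex polytope with a coset of $D^{j+1}\Z_D^d$.

For a set $\Sigma$ of this form, let $\Sigma^\rho$ be obtained by dilating the real coordinate by $\rho>0$. A coset of $D^{j+1}\Z_D^d$ has measure $D^{-(j+1)d}$, and the points of $\Z[1/D]^d$ lying in it form a translate of the lattice $D^{j+1}\Z^d$. Counting lattice points separately for each coset, we find that
\[ |\Sigma^\rho\cap\Z[1/D]^d|=(\vol(\Sigma)+o(1))\rho^d\qquad(\rho\to\infty). \]

Given a large integer $n$, define $\rho$ by $\rho^d\vol(\Omega)=(1+\epsilon)n$. Then $\Omega^\rho\cap\Z[1/D]^d$ contains a set $A$ of size $n$. Since $L(A)\subset L(\Omega)^\rho\cap\Z[1/D]^d$, we have
\[ |L(A)|\leq\big((\gamma+\epsilon)(1+\epsilon)+o(1)\big)n. \]
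Multiplying $A$ by a power of $D$ places it in $\Z^d$ and changes neither $|A|$ nor $|L(A)|$. As $\epsilon$ is arbitrary, this matches the lower bound in part (1) and proves part (2). \qed

\end{document}
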